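\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amsfonts}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\ps}{\textsf{PairSearch}}
\newcommand{\pc}{\textsf{ProductCuts}}

\title{Tight Bounds for Deterministic Rounding of Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $\alpha$-rounding of a convex body $K\subset\R^d$ is an ellipsoid that lies inside $K$ and covers $K$ once it is scaled by $\alpha$ about its center. John's theorem provides a $d$-rounding, and the simplex has no better one. When $K$ is given by an oracle, the shallow-cut ellipsoid method of Gr\"otschel, Lov\'asz and Schrijver finds a $(d+1)\sqrt d$-rounding. The exponent $3/2$ has remained the best known for deterministic polynomial time algorithms since the 1980s. In this paper, we give a deterministic algorithm that finds a $(1+\eps)d$-rounding in time polynomial in the input size and $1/\eps$. This is optimal, including the leading constant. The algorithm is a local search with a determinant objective, as in recent constructions of volumetric spanners, except that it works with \emph{pairs} of points. We then apply the same idea to halfspaces, and obtain a cutting plane method with the same guarantee.
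\end{abstract}

\section{Introduction}\label{sec:intro}
Many algorithms for convex sets begin by choosing coordinates in which the set is not too far from a ball. This step, known as \emph{rounding}, appears in integer programming~\cite{Len83}, in volume computation~\cite{DFK91,KLS97}, and in bandit optimization~\cite{FKM05}. The quality of the coordinates is measured by the ratio between the radii of two concentric balls, one containing the set and one contained in it. John~\cite{Joh48} proved that every convex body in $\R^d$ can be given ratio at most $d$.

If the body is the convex hull of a list of points, John's bound can be matched up to a factor $1+\eps$ by approximating the minimum volume enclosing ellipsoid (MVEE)~\cite{Kha96}. Bhaskara, Mahabadi and Vakilian~\cite{BMV23} showed that a local search over small subsets of the list produces both a coreset for the MVEE and a \emph{volumetric spanner}, that is, a subset that expresses all the points with small coefficients. Each step of such an algorithm scans the list for a point that lies far outside the current ellipsoid.

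In this paper, we consider bodies for which there is no list to scan, and which can only be accessed through an optimization, separation or membership oracle. Finding a point outside a given ellipsoid now means maximizing a norm, and an oracle algorithm with polynomially many calls can do this only up to a factor of about $\sqrt d$~\cite{BF87}. The classical algorithms pay this factor on top of John's. The simplex method of Lenstra~\cite{Len83} has ratio $O(d^{3/2})$, and the shallow-cut ellipsoid method has ratio $(d+1)\sqrt d$; see \cite{Lov86} and \cite[Theorem~4.6.1]{GLS88}. Using the larger test sets of Kochol~\cite{Koc94} saves a factor of order $\sqrt{\log d}$. To the best of our knowledge, no better deterministic polynomial time bound was known. The ratio $O(d)$ had been reached only with exponentially many oracle calls~\cite{HK13}, or by random sampling~\cite{KLS95,KLS97}.

Our main contribution is to show that the extra factor $\sqrt d$ can be avoided altogether. A deterministic local search attains John's bound, up to a factor $1+\eps$, in the oracle model.

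\subsection{Our Results}\label{sec:results}
Let $K\subset\R^d$ be a convex body and let $\eps\in(0,1]$. We look for a point $z$ and an origin-centered ellipsoid $\cE$ such that
\[ z+\cE\ \subseteq\ K\ \subseteq\ z+(1+\eps)d\cdot\cE . \]

\paragraph{Rounding via local search.} We find such a rounding deterministically with $O(d^5\eps^{-2}\log d)$ calls to a linear optimization oracle, regardless of the shape of $K$ (Theorem~\ref{thm:main}). The output includes a certificate: a set of $O(d^2)$ points of $K$ whose convex hull contains the inner ellipsoid, and $O(d^2)$ valid halfspaces whose intersection lies in the outer one.

The algorithm rests on two observations. The first is that a probability distribution on pairs of points of $K$ defines an ellipsoid inside the convex hull of those points. In coordinates where this ellipsoid is the unit ball, its volume can be increased whenever we find $p,q\in K$ with $\ip{p,q}<-(1+\eps)d$. The second is that \emph{we only need to look for such a pair with $p$ among the points we already hold}. For a fixed $p$, finding the best $q$ takes one oracle call. If all of these calls fail, then $\ip{p,q}\ge-(1+\eps)d$ for every $q\in K$ and every $p$ in the convex hull of our points. This hull contains the unit ball, and so $\norm q\le(1+\eps)d$. At no stage do we maximize a norm.

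\paragraph{Separation and membership oracles.} The same idea, applied to products of two valid inequalities, gives a cutting plane method. If $K$ lies in the ball of radius $R$ about the origin and contains some ball of radius $r$, it finds a $(1+\eps)d$-rounding with $O(d^5\eps^{-2}\log(dR/r))$ separation calls (Theorem~\ref{thm:sep}). We also prove the result in the Turing model of~\cite{GLS88}, with weak separation or weak membership oracles (Theorem~\ref{thm:turing}). Taking $\eps=1/d^2$, for instance, replaces the ratio $(d+1)\sqrt d$ by $d+1/d$.

\paragraph{Lower bounds.} No algorithm can have ratio less than $d$, because of the simplex. Moreover, a deterministic algorithm with polynomially many calls has ratio $\Omega(d/\log d)$ even on centrally symmetric bodies. Both facts are known in essence, and we include short proofs in Section~\ref{sec:lower}. Together with our algorithm, they show that giving up symmetry costs at most a logarithmic factor in this model, although it costs a factor $\sqrt d$ in John's theorem.

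\subsection{Related work}\label{sec:related}
Awerbuch and Kleinberg~\cite{AK08} compute approximate barycentric spanners by local search with an optimization oracle. For centrally symmetric bodies this gives ratio $O(d)$, as does the ellipsoid method~\cite[Section~4.6]{GLS88}. Volumetric spanners were introduced by Hazan and Karnin~\cite{HK16}. The objective in our algorithm extends the one in~\cite{BMV23}, which corresponds to using only pairs of the form $(v,-v)$. Our update is a Frank--Wolfe step of the kind used for the MVEE in~\cite{Kha96}, and our initialization is taken from~\cite{BH93,KY05}.

Multiplying valid inequalities is a standard way of deriving quadratic ones~\cite{SA90,LS91}. Burrell and Todd~\cite{BT85} described the ellipsoids of the ellipsoid method as sums of products of \emph{parallel} inequalities. Mittal and Hanasusanto~\cite{MH22} used general products to compute enclosing ellipsoids for explicitly given polytopes. The inequality $\ip{p,q}\ge-d$ is also familiar, since it follows from John's decomposition whenever the unit ball is the largest ellipsoid in $K$. What is new here is the combination of these certificates with a stopping rule that takes polynomially many oracle calls.

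Randomized algorithms round a body by estimating its covariance matrix~\cite{KLS95,KLS97,JLLV21}. They give an approximately isotropic position, which we do not, and the recent ones use fewer oracle calls than we do. Their output is correct only with high probability. Rounding a stream of points is studied in~\cite{MMO24}. For background on John's theorem and on distances between convex bodies, see the survey~\cite{LS26}.

\section{Preliminaries and Notation}\label{sec:prelims}
A convex body is a compact convex set with nonempty interior. We assume $d\ge2$. We write $\norm\cdot$ for the Euclidean norm, $B$ for the unit ball, and $x\odot y:=\frac12(xy^T+yx^T)$. Note that $\tr(x\odot y)=\ip{x,y}$ and $\norm{x\odot y}_F\le\norm x\norm y$. For $\Sigma\succ0$, let
\[ \cE(z,\Sigma):=\{y:(y-z)^T\Sigma^{-1}(y-z)\le1\}. \]

\begin{definition}[$\alpha$-rounding]
An ellipsoid $\cE(z,\Sigma)$ is an $\alpha$-rounding of $K$ if $\cE(z,\Sigma)\subseteq K\subseteq\cE(z,\alpha^2\Sigma)$.
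\end{definition}

\noindent{\bf Oracles.} An \emph{optimization oracle} takes $c\in\R^d$ and returns a minimizer of $\ip{c,\cdot}$ over $K$. A \emph{separation oracle} takes $y\in\R^d$, and either reports that $y\in K$ or returns an affine function $\ell$ with $\ell\ge0$ on $K$ and $\ell(y)<0$. Sections~\ref{sec:local} and~\ref{sec:apps} use exact oracles and real arithmetic. Appendix~\ref{sec:bits} removes both assumptions.

\medskip
Our algorithms have an input $\eps\in(0,1]$, and use the two parameters
\begin{equation}\label{eq:params}
 \alpha:=(1+\eps)d,\qquad t:=\frac{\eps}{400d^3}.
\end{equation}
The next lemma measures their progress.

\begin{lemma}\label{lem:det}
Let $p,q\in\R^d$ satisfy $\norm p,\norm q\le3d$ and $\ip{p,q}\le-(1+\eps/2)d$. Then the matrix $G:=(1-t)I-t\,p\odot q$ satisfies
\[ G\succeq\frac12I\qquad\text{and}\qquad\ln\det G\ge\frac{\eps^2}{1600d^2}. \]
\end{lemma}
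\begin{proof}
Write $G=I+tH$ with $H=-I-p\odot q$. We have $\tr H=-d-\ip{p,q}\ge\eps d/2$ and $\norm H_F\le\sqrt d+9d^2\le10d^2$. In particular $t\norm H_F\le1/2$, which gives the first claim. We now apply the inequality $\ln(1+x)\ge x-x^2$, valid for $x\ge-1/2$, to the eigenvalues of $tH$:
\[ \ln\det G\ge t\tr H-t^2\norm H_F^2\ge t\Big(\frac{\eps d}2-100td^4\Big)=\frac{t\eps d}4=\frac{\eps^2}{1600d^2}. \qedhere \]
\end{proof}

\subsection{Pair Systems}\label{sec:pairs}
\begin{definition}[Pair system]
A pair system in $K$ is a finitely supported probability distribution $\mu$ on $K\times K$. We denote by $S(\mu)$ the set of points that occur in its pairs. With $(x,x')$ drawn from $\mu$, define
\[ z(\mu):=\E\,\frac{x+x'}2,\qquad\Sigma(\mu):=-\E\big[(x-z(\mu))\odot(x'-z(\mu))\big]=z(\mu)z(\mu)^T-\E[x\odot x']. \]
\end{definition}

The matrix $\Sigma(\mu)$ may be indefinite, but our algorithm keeps it positive definite. In that case, with $z=z(\mu)$ and $\Sigma=\Sigma(\mu)$, we write
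\[ \cE(\mu):=\cE(z,\Sigma),\qquad\ip{x,y}_\mu:=(x-z)^T\Sigma^{-1}(y-z),\qquad\norm x_\mu:=\ip{x,x}_\mu^{1/2}. \]
These definitions commute with invertible affine maps. We can therefore analyze any step in \emph{normalized coordinates}, where $z=0$ and $\Sigma=I$. In these coordinates $\cE(\mu)=B$, and $\ip{\cdot,\cdot}_\mu$ is the usual inner product.

\begin{lemma}\label{lem:inner}
If $\Sigma(\mu)\succ0$, then $\cE(\mu)\subseteq\conv S(\mu)\subseteq K$.
\end{lemma}
\begin{proof}
We use normalized coordinates, so that $\E[x+x']=0$ and $\E[x\odot x']=-I$. Let $c$ be a unit vector, and let $h=\max_{x\in S(\mu)}\ip{c,x}$. Since $0\in\conv S(\mu)$, we have $h\ge0$. Both factors in the following product are nonnegative, so
\[ 0\le\E\big[(h-\ip{c,x})(h-\ip{c,x'})\big]=h^2-h\ip{c,\E[x+x']}+c^T\E[x\odot x']\,c=h^2-1. \]
Thus $h\ge1$ for every unit vector $c$, which means that $\conv S(\mu)\supseteq B$.
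\end{proof}

\noindent\emph{Remark.} Two examples are useful to keep in mind. The uniform distribution on the pairs $(v_i,-v_i)$, $i\in[k]$, has $\Sigma=\frac1k\sum_iv_iv_i^T$, which is the matrix used for volumetric spanners. The uniform distribution on pairs of distinct vertices of a regular simplex gives exactly its inscribed ball. When this ball is $B$, any two distinct vertices have inner product $-d$.

\medskip
\noindent{\bf Pruning.} Both $z(\mu)$ and $\Sigma(\mu)$ are determined by the mean of $(x+x',\,x\odot x')$, which lies in a space of dimension $\binom{d+2}2-1$. By Carath\'eodory's theorem, we can reweight the pairs of $\mu$ so that at most $\binom{d+2}2$ of them have nonzero weight, without changing $z(\mu)$ or $\Sigma(\mu)$. We call this \emph{pruning}. It takes only linear algebra, and afterwards $|S(\mu)|\le(d+1)(d+2)$.

\section{Local Search Algorithm for Rounding}\label{sec:local}
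The procedure \ps{} is given in Algorithm~\ref{alg:pair}. The function $\ip{p,\cdot}_\mu$ is affine, so checking the loop condition takes one oracle call for each $p\in S(\mu)$. If the pair that we find contains a very distant point, we replace it by a shorter pair on the line through that point and the center.

\begin{algorithm}[ht]
\caption{Procedure \ps}\label{alg:pair}
\begin{algorithmic}[1]
\STATE {\bf Input:} Optimization oracle for $K\subset\R^d$, parameter $\eps\in(0,1]$; $\alpha$ and $t$ as in~\eqref{eq:params}
\STATE {\bf Output:} Pair system $\mu$
\STATE Set $\mu\leftarrow\mu_0$, the initial system defined below
\WHILE{for some $p\in S(\mu)$, the minimizer $q$ of $\ip{p,\cdot}_\mu$ over $K$ has $\ip{p,q}_\mu<-\alpha$}
\IF{one of $p,q$, call it $w$, has $\norm w_\mu>2d$}
\STATE $u\leftarrow(w-z(\mu))/\norm w_\mu$
\STATE $(p,q)\leftarrow(z(\mu)+2d\,u,\ z(\mu)-u)$\label{line:short}
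\ENDIF
\STATE Multiply all weights of $\mu$ by $1-t$, and add the pair $(p,q)$ with weight $t$\label{line:update}
\STATE Prune $\mu$
\ENDWHILE
\STATE Return $\mu$
\end{algorithmic}
\end{algorithm}

\paragraph{Initialization.} For $i=1,\dots,d$, choose a nonzero vector $c_i$ orthogonal to $\delta_1,\dots,\delta_{i-1}$. Let $x_i^+$ maximize and $x_i^-$ minimize $\ip{c_i,\cdot}$ over $K$, and set $\delta_i=x_i^+-x_i^-$. Let $z_0$ be the average of the $2d$ points $x_i^\pm$. We take $\mu_0$ to be uniform on the $d$ pairs
\[ \Big(z_0+\frac{\delta_i}{2d},\ z_0-\frac{\delta_i}{2d}\Big),\qquad i\in[d]. \]
These points lie in $K$, because $z_0\pm\frac{\delta_i}{2d}$ is the average of $x_i^\pm$ and the $d-1$ midpoints $\frac12(x_j^++x_j^-)$, $j\ne i$.

\subsection{Running Time of Local Search}\label{sec:time}
We first show that the initial determinant is not too small, and then that each iteration increases it.

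\begin{lemma}\label{lem:init}
We have $\Sigma(\mu_0)\succ0$. Every pair system $\mu$ in $K$ with $\Sigma(\mu)\succ0$ satisfies $\det\Sigma(\mu)\le d^{4d}\det\Sigma(\mu_0)$.
\end{lemma}
\begin{proof}
Let $C$ and $\Delta$ be the matrices with columns $c_i$ and $\delta_i$. The matrix $C^T\Delta$ is triangular. Its diagonal entries $\ip{c_i,\delta_i}$ are positive, since $K$ has nonempty interior. Hence $C$ and $\Delta$ are invertible, and $\Sigma(\mu_0)=\Delta\Delta^T/(4d^3)\succ0$.

The body $K$ lies in the parallelotope $\{y:\ip{c_i,x_i^-}\le\ip{c_i,y}\le\ip{c_i,x_i^+}\text{ for all }i\}$, whose volume is $\prod_i\ip{c_i,\delta_i}/|\det C|=|\det\Delta|$. The ball $B$ contains a cube of side $2/\sqrt d$. So by Lemma~\ref{lem:inner},
\[ (2/\sqrt d)^d\sqrt{\det\Sigma(\mu)}\le\vol\cE(\mu)\le|\det\Delta|. \]
This gives $\det\Sigma(\mu)\le(d/4)^d(4d^3)^d\det\Sigma(\mu_0)=d^{4d}\det\Sigma(\mu_0)$.
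\end{proof}

\begin{lemma}\label{lem:step}
Suppose that $\Sigma(\mu)\succ0$, and that $p,q\in K$ satisfy $\norm p_\mu,\norm q_\mu\le3d$ and $\ip{p,q}_\mu\le-(1+\eps/2)d$. Let $\mu'$ be the result of the update in Line~\ref{line:update}. Then $\Sigma(\mu')\succ0$, and
\[ \ln\det\Sigma(\mu')\ge\ln\det\Sigma(\mu)+\frac{\eps^2}{1600d^2}. \]
\end{lemma}
\begin{proof}
Use the normalized coordinates of $\mu$. Under $\mu'$, the mean of $x\odot x'$ is $-(1-t)I+t\,p\odot q$. Therefore
\[ \Sigma(\mu')=z(\mu')z(\mu')^T+(1-t)I-t\,p\odot q\ \succeq\ (1-t)I-t\,p\odot q, \]
and Lemma~\ref{lem:det} applies.
\end{proof}

\begin{lemma}\label{lem:time}
Throughout \ps, $\mu$ is a pair system in $K$ with $\Sigma(\mu)\succ0$. The procedure performs at most $6400\,\eps^{-2}d^3\ln d$ updates.
\end{lemma}
\begin{proof}
We check by induction that the pair used in Line~\ref{line:update} meets the conditions of Lemma~\ref{lem:step}. This is immediate if Line~\ref{line:short} is not executed. Otherwise, in normalized coordinates, the pair is $(2d\,u,-u)$ with $u=w/\norm w$. By Lemma~\ref{lem:inner} we have $B\subseteq K$, so $-u\in K$. The point $2d\,u$ is on the segment from $0$ to $w$, so it is in $K$ as well. Both norms are at most $2d$, and the inner product is $-2d\le-(1+\eps/2)d$.

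Thus each update increases $\ln\det\Sigma(\mu)$ by at least $\eps^2/(1600d^2)$. By Lemma~\ref{lem:init}, the total increase is at most $4d\ln d$.
\end{proof}

\subsection{Analysis of Local Search}\label{sec:analysis}
When the procedure stops, its oracle calls have shown that $K$ is contained in the polyhedron
\[ Q(\mu):=\{y:\ip{p,y}_\mu\ge-\alpha\ \text{ for all }p\in S(\mu)\}. \]
In normalized coordinates, $Q(\mu)$ is the polar of $\conv S(\mu)$, reflected and scaled by $\alpha$. The same points that certify the inner ellipsoid therefore also certify the outer one.

\begin{lemma}\label{lem:outer}
If $\Sigma(\mu)\succ0$, then $Q(\mu)\subseteq\cE(z(\mu),\alpha^2\Sigma(\mu))$.
\end{lemma}
\begin{proof}
Use normalized coordinates, and let $y\in Q(\mu)$ be nonzero. The inequality $\ip{p,y}\ge-\alpha$ holds for all $p\in S(\mu)$, and hence for all $p\in\conv S(\mu)$. By Lemma~\ref{lem:inner}, we may take $p=-y/\norm y$. This gives $\norm y\le\alpha$.
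\end{proof}

\subsection{Rounding with an Optimization Oracle}
Putting the lemmas together gives our main result.

\begin{theorem}[Deterministic rounding]\label{thm:main}
Let $K\subset\R^d$ be any convex body given by an optimization oracle, and let $\eps\in(0,1]$. The procedure \ps{} makes $O(d^5\eps^{-2}\log d)$ oracle calls and $\mathrm{poly}(d,1/\eps)$ arithmetic operations. It returns a pair system $\mu$ with $|S(\mu)|\le(d+1)(d+2)$ such that, for $z=z(\mu)$ and $\Sigma=\Sigma(\mu)$,
\[ \cE(z,\Sigma)\ \subseteq\ \conv S(\mu)\ \subseteq\ K\ \subseteq\ Q(\mu)\ \subseteq\ \cE\big(z,(1+\eps)^2d^2\,\Sigma\big). \]
In particular, $\cE(z,\Sigma)$ is a $(1+\eps)d$-rounding of $K$.
\end{theorem}
\begin{proof}
The first two inclusions are Lemma~\ref{lem:inner}, the third is the stopping condition, and the fourth is Lemma~\ref{lem:outer}. The initialization makes $2d$ oracle calls, and each check of the loop condition makes at most $(d+1)(d+2)$. The number of checks is bounded using Lemma~\ref{lem:time}.
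\end{proof}

Note that the proof does not use John's theorem, and that $\cE(\mu)$ need not be close to the largest ellipsoid in $K$. For example, if $K$ is a ball, the procedure may stop with an ellipsoid that is $\sqrt d$ times smaller. The next section shows that a loss of this kind cannot be avoided.

\subsection{Lower Bounds}\label{sec:lower}
The first part of the following theorem is classical. The second is a variant of the argument of B\'ar\'any and F\"uredi~\cite{BF87}.

\begin{theorem}[Lower bounds for rounding]\label{thm:lower}
\leavevmode
\begin{enumerate}
\item A $d$-dimensional simplex has no $\beta$-rounding with $\beta<d$.
\item Suppose that a deterministic algorithm outputs a $\beta$-rounding of every origin-symmetric convex body $K$ with $B/\sqrt d\subseteq K\subseteq\sqrt dB$, using at most $N$ calls to optimization and separation oracles. Then $\beta\ge d/(2\ln(2N+2d))$.
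\end{enumerate}
\end{theorem}
\begin{proof}
For the first part, let $z$ be the center of a $\beta$-rounding of the simplex. There is a vertex $v$ for which the barycentric coordinate $\lambda$ of $z$ is at most $1/(d+1)$. The point $z-(v-z)/\beta$ lies in the inner ellipsoid, so its coordinate $\lambda-(1-\lambda)/\beta$ is nonnegative. Hence $\beta\ge(1-\lambda)/\lambda\ge d$.

For the second part, run the algorithm on $B$, and separate each queried point $y\notin B$ by the tangent hyperplane at $y/\norm y$. Let $U$ consist of the vectors $\pm e_1,\dots,\pm e_d$ and the vectors $\pm y/\norm y$ for all nonzero queries $y$ of either type. The answers are valid for both $P=\conv U$ and its polar $P^\circ$, and both bodies satisfy the assumption. So the output $\cE(z,A^2)$, with $A\succ0$, is a $\beta$-rounding of both. By symmetry, $AB\subseteq P$ and $P^\circ\subseteq\beta AB$. Taking polars in the second inclusion gives $\beta^{-1}A^{-1}B\subseteq P$.

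Let $\theta$ be a uniformly random unit vector, and let $h(\theta)=\max_{u\in U}\ip{\theta,u}$. The two inclusions give $\theta^TA\theta\le h(\theta)$ and $\beta^{-1}\theta^TA^{-1}\theta\le h(\theta)$. Since $\E e^{s\ip{\theta,u}}\le e^{s^2/(2d)}$ for every unit vector $u$, we have $\E h(\theta)\le\sqrt{2\ln|U|/d}$. Therefore
\[ \frac1\beta\le\frac{\tr A}d\cdot\frac{\tr A^{-1}}{\beta d}\le\big(\E h(\theta)\big)^2\le\frac{2\ln(2N+2d)}d. \qedhere \]
\end{proof}

\section{Applications of Local Search to Cutting Plane Methods}\label{sec:apps}
An optimization oracle can be simulated with a separation oracle, but there is also a direct algorithm, in which halfspaces take the place of points. It has the same form as the shallow-cut ellipsoid method. We keep an ellipsoid that contains $K$, query some points near its center, and shrink the ellipsoid when one of them is cut off. The difference is that the test points are determined by the earlier cuts, and that each update uses the product of two cuts.

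\begin{theorem}[Rounding with a separation oracle]\label{thm:sep}
Let $K\subseteq RB$ be a convex body given by a separation oracle, and suppose that $K$ contains a ball of radius $r$, whose center is unknown. Given $R$ and $\eps\in(0,1]$, the procedure \pc{} below finds a $(1+\eps)d$-rounding of $K$. It is deterministic, and it makes $O(d^5\eps^{-2}\log(dR/r))$ oracle calls.
\end{theorem}

Call a nonconstant affine function a \emph{cut} if it is nonnegative on $K$. The procedure maintains a strictly concave quadratic function
\[ \Phi=\sum_j\lambda_j\,\ell_j\ell_j',\qquad\text{where }\lambda_j>0\text{ and }\ell_j,\ell_j'\text{ are cuts}. \]
Since $\Phi\ge0$ on $K$, the set $\cE(\Phi):=\{y:\Phi(y)\ge0\}$ is an ellipsoid containing $K$. By Carath\'eodory's theorem for cones, we can always reduce the sum to at most $\binom{d+2}2$ terms. Let $F$ be the set of cuts that appear in it. Initially $\Phi(y)=\sum_{i=1}^d(R+y_i)(R-y_i)$, so $\cE(\Phi)=\sqrt dRB$.

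\paragraph{Procedure \pc.} At the start of each round, scale $\Phi$ by a positive constant and choose affine coordinates so that $\Phi(y)=1-\norm y^2$. Write $\ell_c(y):=1+\ip{c,y}$. We say that a cut $a+\ip{c,y}$ is \emph{deep} if $\norm c\ge2da$. A cut that is not deep has $a>0$, and we scale it to the form $\ell_c$ with $\norm c<2d$. The round proceeds as follows.
\begin{enumerate}
\item If $F$ contains a deep cut, go to Step 3. Otherwise, query the point $c/\alpha$ for every $\ell_c\in F$. If all these points are in $K$, stop and output $B/\alpha$, expressed in the original coordinates.
\item Take a point $c/\alpha\notin K$, and the cut returned for it. If this cut is deep, go to Step 3. Otherwise write it as $\ell_{c'}$, set $(p,q)=(c,c')$, and go to Step 4.
\item Let $a+\ip{c,y}$ be the deep cut, and let $u=c/\norm c$. Set $(p,q)=(2d\,u,-u)$.
\item Replace $\Phi$ by $\Phi':=(1-t)\Phi+t\,\ell_p\ell_q$, and reduce the number of terms.
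\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
We first show that the output is correct. Suppose that the procedure stops. Every point at which all the cuts of $F$ are nonnegative has $\Phi\ge0$, and so lies in $B$. We claim that $\conv\{c:\ell_c\in F\}\supseteq B$. If not, there are a unit vector $v$ and a number $s>1$ with $s\ip{c,v}\le1$ for all $\ell_c\in F$. Then all cuts of $F$ are nonnegative at $-sv\notin B$, a contradiction. Since all the points $c/\alpha$ are in $K$, we obtain $B/\alpha\subseteq K\subseteq B$.

Next, we show that whenever Step 4 is reached, $\ell_p$ and $\ell_q$ are cuts with
\begin{equation}\label{eq:cutpair}
 \norm p,\norm q\le2d\qquad\text{and}\qquad\ip{p,q}\le-\alpha.
\end{equation}
If the pair comes from Step 2, this holds because $\ell_{c'}(c/\alpha)<0$ and neither cut is deep. If it comes from Step 3, every $y\in K$ has $\ip{u,y}\ge-a/\norm c\ge-1/(2d)$, so $\ell_p$ is a cut. The function $\ell_q$ is a cut because $K\subseteq B$. Finally, $\ip{p,q}=-2d\le-\alpha$.

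It remains to bound the number of rounds. With $m=\frac12(p+q)$ and $G=(1-t)I-t\,p\odot q$, we have
\[ \Phi'(y)=1+2t\ip{m,y}-y^TGy. \]
By~\eqref{eq:cutpair} and Lemma~\ref{lem:det}, $G\succeq I/2$. So $\Phi'$ is strictly concave, and its maximum is $M=1+t^2m^TG^{-1}m\le1+8t^2d^2$. The ellipsoid $\cE(\Phi')$ is a translate of $\cE(0,MG^{-1})$. Using Lemma~\ref{lem:det} again,
\[ 2\ln\frac{\vol\cE(\Phi')}{\vol\cE(\Phi)}=d\ln M-\ln\det G\le\frac{\eps^2}{20000d^3}-\frac{\eps^2}{1600d^2}\le-\frac{\eps^2}{2000d^2}. \]
The volume starts at $\vol(\sqrt dRB)$ and never falls below $\vol(rB)$. Hence there are at most $4000\,\eps^{-2}d^3\ln(\sqrt dR/r)$ updates. Each round makes at most $(d+1)(d+2)$ queries.
\end{proof}

\section{Conclusion}\label{sec:conclusion}
We showed that John's bound can be attained, up to a factor $1+\eps$, by a deterministic polynomial time algorithm that sees the body only through an oracle. This improves the classical exponent $3/2$ to the optimal exponent $1$. We do not claim that the number of oracle calls is optimal, and it would be interesting to know whether a nearly linear number suffices for ratio $O(d)$. Our results also leave open whether the dependence on $1/\eps$ can be made polylogarithmic, and whether ratio $O(d/\log d)$ can be reached for symmetric bodies.

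\appendix
\section{Weak Oracles and Bit Complexity}\label{sec:bits}
We now carry out \ps{} in the Turing model. A weak separation or membership oracle, as defined in~\cite[Section~2.1]{GLS88}, takes a rational tolerance as part of each query and may err within that tolerance. We use the following standard reductions.

\begin{fact}[{\cite[Sections 4.2, 4.3 and 4.6]{GLS88}}]\label{fact:gls}
Let $K\subseteq RB$ be a convex body that contains a ball of radius $r$, where $r$ and $R$ are given rationals.
\begin{enumerate}
\item From a weak separation oracle, one can compute rational $a$ and $r'>0$ with $a+r'B\subseteq K$.
\item Suppose that a rational $a$ with $a+rB\subseteq K$ is given, along with a weak separation or weak membership oracle. For any rational $c$ and $\eta>0$, one can compute a rational point $q$ within distance $\eta$ of $K$ such that $\ip{c,q}\le\min_{y\in K}\ip{c,y}+\eta$.
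\end{enumerate}
Both algorithms are deterministic, and run in time polynomial in $d$ and the encoding length of their input.
\end{fact}

In~\cite{GLS88}, the minimum in the second part is taken over the points at depth at least $\eta$ in $K$. For $\eta<r$, every $y\in K$ is within $2R\eta/r$ of such a point, namely $y+(\eta/r)(a-y)$. The form above follows by decreasing $\eta$.

\begin{theorem}[Rounding in the Turing model]\label{thm:turing}
Let $K\subseteq RB$ be a convex body containing a ball of radius $r$, with $r,R$ given rationals. Suppose that $K$ is given by a weak separation oracle, or by a weak membership oracle together with a rational center of such a ball. For any rational $\eps\in(0,1]$, a deterministic algorithm computes rational $z$ and $\Sigma\succ0$ such that $\cE(z,\Sigma)$ is a $(1+\eps)d$-rounding of $K$. Its running time is polynomial in $d$, $1/\eps$, and the encoding length of the input.
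\end{theorem}
\begin{proof}
By the first part of Fact~\ref{fact:gls}, we may assume that we know $a$ with $a+rB\subseteq K$. Start from the uniform distribution on the pairs $(a+re_i,a-re_i)$, for which $\Sigma=(r^2/d)I$. We will only make updates that satisfy the conditions of Lemma~\ref{lem:step}, and we will not prune. Thus $\det\Sigma(\mu)$ always increases, and $\cE(\mu)\subseteq K\subseteq RB$. This has two consequences. First, the number of updates is at most
\[ T:=1600\,\eps^{-2}d^3\ln(dR^2/r^2). \]
Second, every semi-axis of $\cE(\mu)$ has length at least $\rho:=(r/d)^d/R^{d-1}$. Set $\kappa:=\eps/(100d)$. A Euclidean error of $\kappa\rho$ in the original coordinates is then an error of at most $\kappa$ in normalized coordinates. We describe an iteration in normalized coordinates, but all computations are done in the original ones, where they are rational.

\emph{Testing.} For each $p\in S(\mu)$, use Fact~\ref{fact:gls} to find a point $q$ within distance $\kappa$ of $K$ such that $\ip{p,q}\le\min_{y\in K}\ip{p,y}+\kappa$. If $\ip{p,q}\ge-\alpha+\kappa$ for every $p$, then $K\subseteq Q(\mu)$. We stop, and Lemmas~\ref{lem:inner} and~\ref{lem:outer} show that $\cE(\mu)$ is an $\alpha$-rounding. Otherwise we have a pair with $\ip{p,q}<-\alpha+\kappa\le-(1+3\eps/4)d$.

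\emph{Shortening.} Suppose that one of $p,q$, call it $w$, has $\norm w>2d$. Compute a rational $s$ with $\norm w\le s\le(1+\kappa)\norm w$, and replace the pair by $(2d\,w/s,\,-w/s)$. The first point is within $\kappa$ of $K$, because $0\in K$ and $2d/s<1$. The second lies in $B\subseteq K$. Their inner product is at most $-2d/(1+\kappa)^2\le-7d/4$. So in all cases we now have points $p,q$ within $\kappa$ of $K$ such that
\[ \norm p,\norm q\le2d\qquad\text{and}\qquad\ip{p,q}\le-(1+3\eps/4)d. \]

\emph{Moving to a grid.} For $x\in\{p,q\}$, let $\hat x$ be a point nearest to $(1-2\kappa)x$ in the fixed grid $(\kappa\rho/d)\mathbb Z^d$ of the original coordinates. In normalized coordinates, $\hat x=(1-2\kappa)x+v$ with $\norm v\le\kappa$. Since $x$ is within $\kappa$ of $K$, we get
\[ \hat x\in(1-2\kappa)K+2\kappa B\subseteq K. \]
Moreover $\norm{\hat x}\le3d$ and $\norm{\hat x-x}\le5d\kappa$. Hence
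\[ \ip{\hat p,\hat q}\le\ip{p,q}+25d^2\kappa\le-(1+\eps/2)d. \]
The pair $(\hat p,\hat q)$ satisfies the conditions of Lemma~\ref{lem:step}, and we use it for the update.

Finally, we bound the sizes of the numbers. The system has at most $d+T$ pairs. Each of its points is either an initial point or a grid point in $RB$, so it has polynomial encoding length. Each pair enters with weight $1/d$ or $t$, and this weight is later multiplied by $1-t$ at most $T$ times. Therefore $z(\mu)$, $\Sigma(\mu)$ and $\Sigma(\mu)^{-1}$ have polynomial encoding length throughout, and every iteration takes polynomial time.
\end{proof}

\end{document}
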